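\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\Xg}{X^{\mathrm{good}}}
\newcommand{\co}{\colon\thinspace}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Goldman bracket on a character variety]{The Goldman bracket on a character variety characterizes homeomorphisms}
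\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a simply connected complex simple group that is not of type $A_{2n}$, $E_6$ or $G_2$. We prove that every isomorphism between $G$-character varieties of compact oriented surfaces of genus at least three that respects the Goldman bracket is induced by a homeomorphism, up to an automorphism of $G$ and a central character. For closed surfaces, the same holds for every isomorphism of varieties.
\end{abstract}

\maketitle

\section{Introduction}

A compact surface $\Sigma$ and a complex simple group $G$ determine an affine variety, the \emph{character variety} $X(\Sigma)=\Hom(\pi_1(\Sigma),G)/\!/G$. A basic rigidity question is whether an isomorphism between two such varieties comes from a homeomorphism. In general it does not. If $\Sigma$ has boundary then $\pi_1(\Sigma)$ is free, so $X(\Sigma)$ depends only on the Euler characteristic, and every automorphism of the free group acts on it.

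Gadgil~\cite{Ga} showed that, among homotopy equivalences of surfaces with boundary, the Goldman bracket of curves singles out the orientation-preserving homeomorphisms. The same bracket makes $X(\Sigma)$ a Poisson variety~\cite{Go}. In this paper we show that it singles out homeomorphisms among \emph{all} isomorphisms of character varieties, with no map between the surfaces given in advance.

Throughout, surfaces are compact, connected, oriented and of genus at least $3$, with possibly empty boundary. The group $G$ is one of the simply connected complex groups
\begin{equation}\label{list}
\Sp_{2n}\ (n\geq 2),\qquad \Spin_n\ (n\geq 7),\qquad F_4,\qquad E_7,\qquad E_8,\qquad \SL_{2n}\ (n\geq 1).
\end{equation}
We call a map $\Phi\co X(\Sigma_1)\to X(\Sigma_2)$ \emph{geometric} if
$$\Phi[\rho]=[\chi\cdot(\sigma\circ\rho\circ h_*)]$$
for a homeomorphism $h\co\Sigma_2\to\Sigma_1$, an automorphism $\sigma$ of $G$, and a homomorphism $\chi$ from $\pi_1(\Sigma_2)$ to the centre $Z(G)$.

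\begin{theorem}\label{main}
For an isomorphism of algebraic varieties $\Phi\co X(\Sigma_1)\to X(\Sigma_2)$, the following are equivalent.
\begin{enumerate}
\item $\Phi$ is geometric.
\item $\Phi^*$ commutes with the Goldman bracket up to an overall sign.
\item $\Phi^*$ maps the centre of the Poisson algebra $\C[X(\Sigma_2)]$ onto that of $\C[X(\Sigma_1)]$.
\end{enumerate}
The sign in (2) is positive exactly when the homeomorphism preserves orientation.
\end{theorem}

On a closed surface the centre consists of the constants, so that (3) always holds. Write $\Mod(\Sigma)$ for the group of isotopy classes of all homeomorphisms of $\Sigma$.

\begin{corollary}\label{closed}
If $\Sigma$ is closed, the automorphism group of the variety $X(\Sigma)$ is
$$H^1(\Sigma;Z(G))\rtimes\big(\Mod(\Sigma)\times\Out(G)\big).$$
In particular, for $G=F_4$ and $G=E_8$ it is $\Mod(\Sigma)$.
\end{corollary}

For $G=\SL_2$, the corollary is due to March\'e and Simon~\cite{MS}, and Kim~\cite{Ki} has treated punctured surfaces. That the Poisson structure distinguishes surfaces with the same fundamental group was observed in~\cite{La,BHJL}. We know of no earlier determination of the isomorphisms for the symplectic, spin or exceptional groups.

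From~\cite{MS} we take the strategy of passing from points at infinity of $X(\Sigma)$ to actions on trees, and from there to Ivanov's theorem on the curve complex. The difficulty in higher rank is that a point at infinity gives an action on a building, which need not single out any simple curve. We get around this by working with a form of $G$ that has rank one over a large field, so that its building is a tree. The main point is that $\Phi$ respects this form. This is seen first near the trivial representation, and is then carried to infinity along a twist flow.

The list~\eqref{list} consists exactly of the simply connected simple groups with an inner form of rank one. Our argument does not cover the remaining types $A_{2n}$, $E_6$ and $G_2$, nor surfaces of genus less than $3$.

\section{Preliminaries}

\subsection{Character varieties}
Let $\Sigma$ have $b$ boundary components and Euler characteristic $-e$, so $e\geq 4$. We write $\pi=\pi_1(\Sigma)$, $R=\Hom(\pi,G)$, $X=X(\Sigma)$ and $A=\C[X]$. Let $\g$ be the Lie algebra of $G$, $T$ a maximal torus, $W$ the Weyl group and $\Lambda$ the character group of $T$. As $G$ is simply connected, $T/W$ is an affine space, $T^W=Z(G)$, and the centralizer of a regular semisimple element is a maximal torus.

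A representation is \emph{good} if its image lies in no proper parabolic subgroup and has centralizer $Z(G)$. Equivalently, its orbit is closed and its stabilizer is $Z(G)$. The good representations form a smooth open set $U\subset R$ of dimension $(e+1)\dim G$. It is a principal $G_{\ad}$-bundle over an open set $\Xg\subset X$, and is the full preimage of that set.

\begin{lemma}\label{codim}
The variety $R$ is irreducible, normal and Cohen--Macaulay, and $R\setminus U$ has codimension at least $3$.
\end{lemma}
\begin{proof}
If $b>0$ then $R=G^{e+1}$. If $b=0$ then $R$ is irreducible~\cite{Li}, and is locally cut out of $G^{e+2}$ by $\dim G$ equations. So all the claims follow once we show that $\dim(R\setminus U)\leq (e+1)\dim G-3$.

Let $\rho$ have a closed orbit, with stabilizer $S\neq Z(G)$. The group $S$ is reductive, with Lie algebra $\s=H^0(\pi,\g)$. By the Euler characteristic formula and Poincar\'e duality, the $S$-module $H^1=H^1(\pi,\g)$ is isomorphic to $\g^{\oplus e}\oplus\s^{\oplus j}$, where $j=2$ if $b=0$ and $j=1$ otherwise. Write $H^1=(H^1)^S\oplus V$. Put $d=\dim\g/\g^S$ and $z=\dim\s^S$, and let $p$ be the number of positive roots of $S$. Then $\dim V=ed+j(\dim S-z)$.

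As $V$ is self-dual, the Hilbert--Mumford criterion shows that its null cone has dimension at most $p+\frac12\dim V$. By the slice theorem~\cite{Lu}, the part of $R$ lying over the stratum of $X$ with stabilizer $S$ has dimension at most
$$\dim G/S+\dim (H^1)^S+p+\tfrac12\dim V\leq (e+1)\dim G-\tfrac12ed+z+p.$$
Now $\g/\g^S$ contains $[\s,\s]$ and the non-zero weight spaces of the connected centre of $S^0$. These weights occur in opposite pairs and span a space of dimension at least $z$, so $d\geq 2p+2z$. Also $d\geq2$, as $S$ contains a non-central semisimple element. Hence $\frac12ed-z-p\geq\frac12(e-1)d\geq 3$. There are finitely many strata, and the lemma follows.
\end{proof}

\subsection{The Goldman bracket}
For a loop $\gamma$, let $E_\gamma\subset A$ be the ring of functions $[\rho]\mapsto\varphi(\rho(\gamma))$, with $\varphi$ a regular class function on $G$. By a \emph{curve} we mean an essential, non-peripheral simple closed curve, up to isotopy. We regard a curve as disjoint from itself.

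If $c$ is a curve and $s\in G$ commutes with $\rho(c)$, we can cut the flat bundle of $\rho$ along $c$ and reglue it by $s$. This is called \emph{twisting} along $c$. Twists along disjoint curves commute, and twisting by $\rho(c)^{\pm1}$ is the action of the Dehn twist $D_c$.

The Killing form determines a Poisson bracket on $A$, the Goldman bracket. We need only the following properties (see~\cite{GHJW,La,BHJL} for surfaces with boundary).

\begin{theorem}[Goldman~\cite{Go}]\label{gold}
\leavevmode
\begin{enumerate}
\item A geometric map preserves the bracket or changes its sign, according as the homeomorphism preserves or reverses orientation.
\item For a curve $c$, the Hamiltonian vector field of $\varphi(\rho(c))$ on $\Xg$ is the infinitesimal twist by the gradient of $\varphi$ at $\rho(c)$. That is, up to sign, it is the image of this gradient under the Mayer--Vietoris map $H^0(c,\g)\to H^1(\Sigma,\g)$.
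\item The centre of $A$ contains $E_\gamma$ for each boundary component $\gamma$, and has transcendence degree $b\dim T$.
\end{enumerate}
\end{theorem}

Let $B_c\subset A$ be the ring of functions that are unchanged by twisting along $c$ whenever $\rho(c)$ is regular semisimple. At a regular element of $G$, the gradients of the fundamental characters form a basis of the Lie algebra of the centralizer~\cite{St}. So by~(2), \emph{the centre of $A$ is contained in every $B_c$.}

For curves $c$ and $d$, we have
\begin{equation}\label{disjoint}
E_d\subset B_c\iff\text{$c$ and $d$ are disjoint}.
\end{equation}
One direction is clear. For the other, compose a Fuchsian representation with the principal homomorphism $\SL_2\to G$. If $d$ crosses $c$, its length, and hence its trace in $\g$, is unbounded under Fenchel--Nielsen twisting along $c$.

For a pants decomposition $P$, put $B_P=\bigcap_{c\in P}B_c$. By~\eqref{disjoint}, the ring $B_c$ determines $c$, and $B_{P'}\subset B_P$ only if $P'=P$.

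\subsection{Groups of rank one}
An \emph{inner form} of $G$ over a field $k\supset\C$ is a $k$-group $H$ obtained by twisting $G$ by a Galois cocycle with values in $G_{\ad}$. The same cocycle twists $R$ into $\Hom(\pi,H)$ and leaves $X$ unchanged. Thus the good representations in $H$ form an $H_{\ad}$-torsor over $\Xg_k$. The \emph{rank} of $H$ is the dimension of a maximal $k$-split torus. It does not change on passing from $k$ to $k((u))$.

\begin{theorem}[Tits~\cite{Ti1,Ti2}]\label{tits}
Each group in~\eqref{list} has an inner form of rank one over some field $k\supset\C$.
\end{theorem}

We recall the examples. For $\Sp_{2n}$, take the unitary group of a hermitian form of Witt index one over a quaternion division algebra. For $\Spin_n$, take the spin group of a quadratic form of Witt index one, with trivial discriminant if $n$ is even. For $\SL_{2n}$, take $\SL_2(D)$ with $D$ a central division algebra of degree $n$.

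The groups $F_4$, $E_7$ and $E_8$ have maximal Levi subgroups with derived groups $\Spin_7$, $E_6$ and $\Spin_{14}$, and one twists by a torsor under the derived group that makes it anisotropic. Such torsors are given, respectively, by an octonion division algebra, an Albert division algebra, and the difference of the pure parts of two independent generic $3$-fold Pfister forms.

\begin{theorem}\label{fields}
Let $H$ be a semisimple group over a field $F$ of characteristic zero.
\begin{enumerate}
\item If $H$ has rank one, then $H(F((t)))$ acts on a simplicial tree, and a subgroup fixes a point if and only if it is bounded.
\item For every $H$-torsor over $F[t^{\pm1}]$ there is an $N\geq1$ such that its pull-back under $t\mapsto t^N$ is constant, i.e., comes from a torsor over $F$.
\end{enumerate}
\end{theorem}

Part~(1) is due to Bruhat and Tits~\cite{BT}. Part~(2) combines two results. A torsor over $F((t))$ becomes constant over some $F((t^{1/N}))$, by Florence~\cite{Fl}. The map $H^1(F[t^{\pm1}],H)\to H^1(F((t)),H)$ is bijective, by Chernousov, Gille and Pianzola~\cite{CGP}.

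\subsection{Mapping class groups}
In genus at least $3$, the group $\Mod(\Sigma)$ acts faithfully on the set of curves. Hence, by~\eqref{disjoint}, it acts faithfully on $X$.

\begin{theorem}[Ivanov~\cite{Iv}]\label{ivanov}
Every permutation of the set of curves that preserves disjointness in both directions is induced by an element of $\Mod(\Sigma)$. Every isomorphism between subgroups of finite index in $\Mod(\Sigma)$ is conjugation by an element of $\Mod(\Sigma)$.
\end{theorem}

\begin{theorem}[Pickrell--Xia~\cite{PX}]\label{ergodic}
Let $K$ be a compact connected Lie group, and fix a conjugacy class in $K$ for each boundary component of a surface with boundary of genus at least $2$. The group generated by Dehn twists acts ergodically, for the Lebesgue measure class, on each component of the corresponding moduli space of representations in $K$.
\end{theorem}

\section{Proof of Theorem~\ref{main}}

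Theorem~\ref{gold} shows that (1) implies (2) and gives the sign. It is immediate that (2) implies (3). It remains to deduce (1) from (3).

We have $\dim X=e\dim G$, and the centre of $A$ has transcendence degree $b\dim T$. So (3) implies that $\Sigma_1$ and $\Sigma_2$ are homeomorphic, and we may take $\Sigma_1=\Sigma_2=\Sigma$. Let $\mathcal G$ be the group of automorphisms of $X$ that preserve the centre of $A$. We first show that a subgroup of finite index in $\mathcal G$ permutes the rings $B_c$. We then show that an automorphism preserving each $B_c$ is geometric.

\subsection{Twisting along a pants decomposition}
Let $P$ be a pants decomposition with $m$ curves, each given an orientation. Let $A_P\subset B_P$ be the ring generated by the functions pulled back from the character varieties of the pairs of pants.

Consider the characters $[\rho]$ such that $\rho$ is good on each pair of pants and $\rho(c)$ is regular semisimple for each $c\in P$. Let $\widetilde X$ be the variety of such characters together with a choice, for each $c\in P$, of an element $\tau_c\in T$ conjugate to $\rho(c)$. This is a $W^m$-covering of an open subset of $X$.

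\begin{lemma}\label{irreducible}
The variety $\widetilde X$ is non-empty and irreducible, and the map $(\tau_c)\co\widetilde X\to T^m$ is dominant.
\end{lemma}
\begin{proof}
The holonomy of the thrice-punctured sphere lifts to $\SL_2$ with all three boundary traces equal to $-2$. All parabolic elements of trace $-2$ are conjugate in $\SL_2(\C)$, so copies of this representation can be glued along $P$. Composing with the principal homomorphism gives $\rho_0\in R$. It is good on each pair of pants, and each $\rho_0(c)$ is the product of a central element and a regular unipotent element.

Let $q\co X\to(T/W)^m$ be given by the fundamental characters of the $\rho(c)$. At $\rho_0$, the group $H^0(\,\cdot\,,\g)$ vanishes on each pair of pants, so $\bigoplus_c H^0(c,\g)\to H^1(\Sigma,\g)$ is injective. By Theorem~\ref{gold}, the coordinates of $q$ have independent Hamiltonian vector fields at $[\rho_0]$. Thus $q$ is a submersion there. This gives non-emptiness and dominance.

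The fibre product $X\times_{(T/W)^m}T^m$ contains $\widetilde X$ as an open set. It is finite and flat over $X$, so each of its components has a point over $[\rho_0]$. There is only one point over $[\rho_0]$, and it is smooth since $q$ is a submersion. Hence there is only one component.
\end{proof}

The choice of $\tau_c$ identifies the centralizer of $\rho(c)$ with $T$. So $T^m$ acts on $\widetilde X$ by twisting, and this action is normalized by $W^m$. Each $f\in A$ is a finite sum of weight vectors on $\widetilde X$,
$$f=\sum_{\mu\in\Lambda^m}f_\mu .$$
The \emph{support} $\{\mu: f_\mu\neq0\}$ is invariant under $W^m$. We have $f\in B_c$ if and only if $\mu_c=0$ throughout the support. Further, for a suitable sign,
\begin{equation}\label{dehn}
f\circ D_c^{\,n}=\sum_\mu\mu_c(\tau_c)^{\pm n}f_\mu .
\end{equation}
In particular, \emph{for $n\neq0$ the ring of invariants of $D_c^{\,n}$ in $A$ is $B_c$.}

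Let $\mathcal K_c$ be the field generated over $\C(X)$ by the functions $\lambda(\tau_c)$, $\lambda\in\Lambda$. It is a Galois extension with group $W$, independent of $P$, and contains a copy of $\C[T]$.

\begin{lemma}\label{intrinsic}
The ring $B_P$ is the intersection of $A$ with the fraction field of $A_P$. If an automorphism $\Phi$ of $X$ satisfies $\Phi^*B_{P'}=B_P$, there is a bijection $c\mapsto c'$ from $P$ to $P'$ such that $\Phi^*B_{c'}=B_c$ and $\Phi^*$ extends to an isomorphism $\mathcal K_{c'}\to\mathcal K_c$.
\end{lemma}
\begin{proof}
Let $L$ be the fraction field of $A_P$, and let $L'$ be generated over $L$ by all the $\lambda(\tau_c)$. By Lemma~\ref{irreducible}, $L'/L$ is Galois with group $W^m$, and is linearly disjoint from $\C(X)$.

Two representations that are conjugate on each pair of pants differ by twisting. So the $T^m$-orbits in $\widetilde X$ are the common level sets of $A_P$ and the $\tau_c$. Hence $L'$ is the field of $T^m$-invariant rational functions, and $B_P=A\cap L'=A\cap L$.

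By~\eqref{dehn} and the Vandermonde determinant, the ring $AL'$ contains all the $f_\mu$. It is therefore graded by $\Lambda^m$, with pieces of dimension at most one over $L'$. The weights that occur form a $W^m$-invariant monoid $M$. This is a group, as each $W^m$-orbit sums to zero. Thus, for an algebraic closure $\overline L$ of $L$,
$$AL\otimes_L\overline L\cong\overline L[M].$$
The group $M$ is recovered from this ring as its group of units modulo $\overline L^\times$. The Galois group of $\overline L/L$ acts on $M$ through $W^m$.

Write $\Lambda^m\otimes\Q=\bigoplus_{c\in P}V_c$. The $V_c$ are irreducible and pairwise non-isomorphic representations of $W^m$. As $B_c\neq A$, the group $M$ projects non-trivially to each of them. So $M\otimes\Q=\bigoplus V_c$, and the $V_c$ are precisely its irreducible Galois submodules.

Now $B_c$ consists of those elements of $A$ that are sums of units with zero component in $V_c$. The field $\mathcal K_c$ is generated by $\C(X)$ and the fixed field of the kernel of the Galois action on $V_c$. These descriptions involve only the pair of rings $B_P\subset A$, which proves the lemma.
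\end{proof}

\subsection{Lifting near the trivial representation}
Let $x_0\in X$ be the trivial character. Let $\hO_X$ and $\hO_R$ be the completed local rings of $X$ at $x_0$ and of $R$ at the trivial representation. Call an automorphism of $X$ \emph{liftable} if it fixes $x_0$ and its action on $\hO_X$ is induced by a $G$-equivariant automorphism of $\hO_R$. The next lemma adapts a method used for quotients of linear representations by Kuttler and Reichstein~\cite{KR} and by Schwarz~\cite{Sc}.

\begin{lemma}\label{lift}
Every automorphism of $X$ preserves $\Xg$. The liftable automorphisms form a subgroup of finite index in $\Aut(X)$.
\end{lemma}
\begin{proof}
We first show that each derivation of $A$ extends to a $G$-invariant derivation of $\C[R]$. On $U$, the pull-back of the tangent bundle of $X$ is the quotient of $TU$ by the trivial bundle with fibre $\g$. By Lemma~\ref{codim}, $H^1(U,\mathcal O)=0$. So the derivation lifts to a vector field on $U$. This extends to $R$ by normality, and we average it over $G$.

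An invariant derivation preserves the ideal of the fixed set $R^S$ of any subgroup $S\subset G$. So every derivation of $A$ preserves the ideal of the image of $R^S$ in $X$. A point outside $\Xg$ lies in such an image with $S\supsetneq Z(G)$, and this image misses $\Xg$. At a smooth point, no non-zero proper ideal is preserved by all derivations. Hence $\Xg$ is exactly the smooth locus, which proves the first claim.

Taking $S=G$, we see that invariant derivations vanish at the trivial representation, and that all derivations of $A$ vanish at $x_0$. Near $x_0$, the variety $X$ is analytically isomorphic to the quotient by $G$ of a cone in $H^1(\Sigma,\C)\otimes\g$. This is given by the exponential map if $b>0$, and by~\cite{GM} if $b=0$. Scaling the cone gives a vector field that vanishes only at $x_0$. Since algebraic derivations generate the analytic ones, $x_0$ is an isolated point of the common zero set of the derivations of $A$. Thus its orbit under $\Aut(X)$ is finite.

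Let $\m\subset\hO_X$ be the maximal ideal. The groups $\Aut(\hO_X/\m^j)$ are algebraic, so the images in each of them of the later ones stabilize. It follows that the image $\mathcal A_j$ of $\Aut(\hO_X)$ in $\Aut(\hO_X/\m^j)$ is algebraic, and that each element of its Lie algebra comes from a derivation of $\hO_X$. An automorphism acting trivially on $\m/\m^2$ is the exponential of its logarithm. Therefore every automorphism of $\hO_X$ with image in the identity component of $\mathcal A_2$ is a finite product of exponentials of derivations.

A derivation of $\hO_X$ is an $\hO_X$-linear combination of derivations of $A$. So it lifts to an invariant derivation of $\hO_R$ preserving the maximal ideal, and its exponential lifts too. As $\mathcal A_2$ has finitely many components, the second claim follows.
\end{proof}

\subsection{Actions on trees}
Fix an inner form $H$ of rank one over a field $k\supset\C$, as in Theorem~\ref{tits}, and put $F=k((u))$.

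\begin{lemma}\label{generic}
For each pants decomposition $P$ there is a representation $\rho\co\pi\to H(k[[u]])$ with the following properties.
\begin{enumerate}
\item $\rho$ is trivial modulo $u$.
\item For each $c\in P$, the element $\rho(c)$ commutes with a non-trivial cocharacter $\xi_c\co\Gm\to H$ defined over $F$.
\item Evaluation at $\rho$ is an injection $A\to F$.
\end{enumerate}
\end{lemma}
\begin{proof}
There is a surjection from $\pi$ to a non-abelian free group that kills no curve of $P$. This is trivial if $b>0$, and is due to Baumslag~\cite{Ba} if $b=0$. Send the free generators to elements of $\SL_2(\C[[u^2]])$ that are trivial modulo $u$ and together are generic over $\C$. The image of each $c\in P$ then has trace different from $\pm2$. It has infinite order, and is diagonalizable over $\C((u))$.

As $H$ is isotropic, there is a non-trivial homomorphism $\SL_2\to H$ over $k$. Composing with it gives a representation $\rho_0$ satisfying (1), such that each $\rho_0(c)$ generates a Zariski dense subgroup of a one-dimensional $F$-split torus. Let $Z_c$ be the centralizer of this torus. The conjugation map $H\times Z_c\to H$ is a submersion at $(1,\rho_0(c))$. By the implicit function theorem over $F$, properties (1) and (2) hold on a $u$-adic neighbourhood of $\rho_0$.

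This neighbourhood contains a good representation, obtained by perturbing the images of the free generators. That is a smooth point of $\Hom(\pi,H)$, so there are \'etale coordinates around it defined over $k$. Every ball in $F$ contains infinitely many elements algebraically independent over $k$. We may therefore perturb again to make the values of the coordinates algebraically independent over $k$. This gives~(3).
\end{proof}

The following lemma is the main step.

\begin{lemma}\label{pants}
Every liftable $\Phi\in\mathcal G$ permutes the rings $B_P$.
\end{lemma}
\begin{proof}
Fix $P$, and take $\rho$ and $\xi=(\xi_c)$ from Lemma~\ref{generic}. Let $k'/k$ be a finite Galois extension on which the cocycle defining $H$ is defined. The lift of $\Phi$ acts on the points of $R(k'[[u]])$ that are trivial modulo $u$. It commutes with the Galois group and with $G_{\ad}(k')$, and hence with the twisted Galois action. It therefore takes $\rho$ to another representation in $H(k[[u]])$. Thus $\Phi[\rho]$ is the character of a representation in $H(F)$.

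Twist $\rho$ by $\xi_c(t)$ along each $c\in P$, to obtain $\rho_t\co\pi\to H(F[t^{\pm1}])$. By property~(3), $\rho$ is good on each pair of pants. So $\rho_t$ is good for every value of $t$. By Lemma~\ref{lift}, $t\mapsto\Phi[\rho_t]$ is a morphism $\Gm\to\Xg$ over $F$.

Pull back the $H_{\ad}$-torsor of good representations by this morphism. We have just seen that the fibre at $t=1$ is trivial. By Theorem~\ref{fields}(2), the whole torsor is trivial after a substitution $t\mapsto t^N$. A section gives a representation
$$\rho'_t\co\pi\to H(F[t^{\pm1}]),\qquad [\rho'_t]=\Phi[\rho_{t^N}].$$

Through $\rho'_t$, the group $\pi$ acts on the tree of $H(F((t)))$, which we subdivide so that there are no inversions. Let $\gamma$ be a boundary component and $f\in E_\gamma$. Then $\Phi^*f$ is central, so it lies in $B_P$, and $f(\rho'_t)$ does not depend on $t$. Hence the eigenvalues of $\rho'_t(\gamma)$ are algebraic over $F$. So $\rho'_t(\gamma)$ generates a bounded subgroup, and fixes a vertex.

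We now use a standard construction of Stallings. Choose an equivariant map from the universal cover of $\Sigma$ to the tree that sends each boundary line to a vertex and is transverse to the midpoints of edges. The preimage of the midpoints descends to a closed $1$-manifold in the interior of $\Sigma$. The fundamental group of each complementary region fixes a vertex. Let $P'$ be a pants decomposition containing all the essential, non-peripheral components of this $1$-manifold. Then each pair of pants of $P'$ has bounded image under $\rho'_t$.

Elements of a bounded subgroup have integral traces. The coordinate ring of the character variety of a free group is integral over the ring generated by traces in a faithful representation of $G$, by~\cite{Vi}. Hence, for $f\in\Phi^*A_{P'}$, the Laurent polynomial $f(\rho_t)$ has no pole at $t=0$.

Lift $[\rho]$ to a point of $\widetilde X$ over an algebraic closure of $F$. Each $\xi_c$ becomes a non-zero cocharacter of $T$, and
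$$f(\rho_t)=\sum_\mu f_\mu(\rho)\,t^{\langle\mu,\xi\rangle}.$$
By property~(3) and Lemma~\ref{irreducible}, no non-zero function on $\widetilde X$ vanishes at this point. The non-zero $f_\mu$ are linearly independent, so there is no cancellation in the sum. Thus $\langle\mu,\xi\rangle\geq0$ throughout the support of $f$.

The support is a union of $W^m$-orbits, each of which sums to zero. So $\langle\mu,\xi\rangle=0$ throughout. Varying a single factor of $W^m$, we find that $\langle w\mu_c,\xi_c\rangle$ is independent of $w\in W$, and hence is zero. As $W$ acts irreducibly and $\xi_c\neq0$, we get $\mu_c=0$. Thus $f\in B_P$.

We have shown that $\Phi^*A_{P'}\subset B_P$. By Lemma~\ref{intrinsic}, $\Phi^*B_{P'}\subset B_P$. The same argument for $\Phi^{-1}$ and $P'$ gives a pants decomposition $P''$ with
$$B_{P''}\subset\Phi^*B_{P'}\subset B_P .$$
This forces $P''=P$, and so $\Phi^*B_{P'}=B_P$.
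\end{proof}

\subsection{Automorphisms that fix every curve}
In this subsection, $\Phi$ is an automorphism of $X$ such that $\Phi^*B_c=B_c$ for every curve $c$. Given $\rho$, we write $\rho'$ for a representation with character $\Phi[\rho]$. For $g,g'\in G$, we write $g\sim g'$ if all regular class functions agree on $g$ and $g'$. We represent $\Out(G)$ by diagram automorphisms, which preserve $T$.

\begin{lemma}\label{eigen}
For each oriented non-separating curve $c$, there are $\sigma_c\in\Out(G)$ and $z(c)\in Z(G)$ such that $\rho'(c)\sim z(c)\,\sigma_c(\rho(c))$ for all $\rho$.
\end{lemma}
\begin{proof}
By Lemma~\ref{intrinsic}, $\Phi^*$ extends to an automorphism of $\mathcal K_c$, which normalizes the Galois group $W$. We claim that it preserves $\C[T]$.

Suppose that $b>0$. Then $c$ belongs to a free basis of $\pi$. Let $\mathbf B\supset T$ be a Borel subgroup. Writing $\rho(c)=gyg^{-1}$ with $y\in\mathbf B$ embeds $\mathcal K_c$ in the function field of the connected group $G\times\mathbf B\times G^{e}$. Elements integral over $A$ become regular functions. By Rosenlicht's lemma, an invertible function on a connected algebraic group is a multiple of a character. So the integral closure of $A$ in $\mathcal K_c$ has unit group $\C^\times\times\Lambda$. These units span $\C[T]$, and the claim follows.

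Suppose that $b=0$, and let $f\in\Phi^*E_c$. By~\eqref{disjoint}, $f\in B_d$ for every $d$ disjoint from $c$. Let $K\subset G$ be a maximal compact subgroup, and consider representations in $K$ with $\rho(c)$ in a fixed regular conjugacy class. As $f\in B_c$, it descends to a continuous function on the corresponding moduli space of $\Sigma$ cut along $c$. This function is invariant under Dehn twists. By Theorem~\ref{ergodic}, it is locally constant near good representations. The good characters of representations in $K$ form a totally real submanifold of $X$ of maximal dimension. So $df$ is linearly dependent on the differentials of $E_c$ on a Zariski dense set, and $f$ is algebraic over $E_c$.

The map $X\to T/W$ given by $E_c$ has a section with values in $\Xg$. Namely, take standard generators $a_i,b_i$ of $\pi$ with $a_1=c$. Send $a_1$ to the Steinberg section~\cite{St}, $(a_2,a_3)$ to a fixed good pair, and the other generators to $1$. So the generic fibre of $X\to T/W$ has a smooth rational point, and is therefore geometrically integral. Hence $f$ is a rational function on $T/W$, and restriction to the section shows that $f\in E_c$. The same applies to $\Phi^{-1}$, so $\Phi^*E_c=E_c$. By geometric integrality, $\C[T]$ is the integral closure of $E_c$ in $\mathcal K_c$. This proves the claim.

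We thus have an automorphism of the variety $T$ that normalizes $W$. It has the form $\tau\mapsto z\,\sigma(\tau)$, where $\sigma$ is a group automorphism normalizing $W$ and $z\in T^W=Z(G)$. As $G$ is simply connected, the coroots are the primitive cocharacters negated by reflections in $W$. So $\sigma$ permutes them, and agrees with a diagram automorphism up to an element of $W$.
\end{proof}

\begin{lemma}\label{consistent}
The automorphism $\sigma_c$ is independent of $c$. If $c$ and $d$ meet exactly once, then $z(c^nd)=z(c)^nz(d)$ for all $n\in\Z$.
\end{lemma}
\begin{proof}
Let $c$ and $d$ meet once. The loops $d_n=c^nd$ are non-separating curves. Let $V$ be an irreducible representation whose highest weight $\lambda$ has trivial stabilizer in $\Out(G)$. Take $\rho$ with values in the positive real points of $T$, with $\tau=\rho(c)$ and $\tau_1=\rho(d)$ very general. Then $\rho'(c)$ is conjugate to $z(c)\sigma_c(\tau)$. Computing the trace of $\rho'(d_n)$ in two ways gives
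$$\lambda(z(d_n))\,\tr_V\sigma_{d_n}(\tau^n\tau_1)=\lambda(z(c))^n\sum_\mu a_\mu\,\mu(\sigma_c(\tau))^n,$$
where $\mu$ runs over the weights of $V$ and $a_\mu$ does not depend on $n$.

The elements $z(c)^n$, $z(d_n)$ and $\sigma_{d_n}$ are constant on some infinite set of positive integers $n$. Two combinations of positive real exponentials that agree on such a set have the same terms. Hence, for these $n$, the representations $V\circ\sigma_{d_n}$ and $V\circ\sigma_c$ have the same weights, so that $\sigma_{d_n}=\sigma_c$. Moreover $a_\mu=\zeta\dim(V_\mu)\,\mu(\sigma_c(\tau_1))$ for a root of unity $\zeta$. It follows that for \emph{all} $n$,
$$\lambda(z(d_n))\,\tr_V\sigma_{d_n}(\tau^n\tau_1)=\zeta\,\lambda(z(c))^n\,\tr_V\sigma_c(\tau^n\tau_1).$$

Both traces are positive. Comparing arguments gives $\lambda(z(d_n))=\lambda(z(c)^nz(d))$, and the allowed weights $\lambda$ separate the points of $Z(G)$. Comparing absolute values at $n=0$ gives $\sigma_d=\sigma_c$. Finally, any two non-separating curves are joined by a chain in which consecutive curves meet once.
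\end{proof}

We need one fact about $G$. Let $\omega_i$ be the fundamental weights, $s_i$ the simple reflections and $(a_{ij})$ the Cartan matrix. For $\mu,\nu\in W\omega_i$, the \emph{generalized minor} $\Delta_{\mu,\nu}(g)$ is the matrix entry of $g$ between the one-dimensional weight spaces $\nu$ and $\mu$ of the $i$th fundamental representation. For $s,s'\in T$ we have $\Delta_{\mu,\nu}(sgs')=\mu(s)\nu(s')\Delta_{\mu,\nu}(g)$.

Fomin and Zelevinsky~\cite[Theorems 1.12 and 1.17]{FZ} show that these functions generate the field $\C(G)$. With their normalization, they also show that
\begin{equation}\label{minors}
\Delta_{v\omega_i,w\omega_i}\Delta_{vs_i\omega_i,ws_i\omega_i}-\Delta_{vs_i\omega_i,w\omega_i}\Delta_{v\omega_i,ws_i\omega_i}=\prod_{j\neq i}\Delta_{v\omega_j,w\omega_j}^{-a_{ji}}
\end{equation}
whenever $v,w\in W$ are shorter than $vs_i,ws_i$, respectively. Fix a dense open set $G^*\subset G$ on which the minors are non-zero and separate points. We may take it invariant under left and right multiplication by the normalizer of $T$.

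\begin{lemma}\label{torus}
Let $g,g'\in G^*$. Suppose that there are numbers $x_\mu$ and $y_\nu$ such that $\Delta_{\mu,\nu}(g')=x_\mu y_\nu\Delta_{\mu,\nu}(g)$ for every generalized minor. Then $g'\in TgT$.
\end{lemma}
\begin{proof}
Put $\kappa_i(v)=x_{v\omega_i}x_{vs_i\omega_i}\prod_{j\neq i}x_{v\omega_j}^{a_{ji}}$, and define $\kappa'_i(w)$ similarly from $y$. These are unchanged on replacing $v$ by $vs_i$ or $w$ by $ws_i$. By~\eqref{minors}, $\kappa_i(v)\kappa_i'(w)=1$ for all $v$ and $w$. So $\kappa_i$ and $\kappa_i'$ are constant.

We may multiply $x$, and divide $y$, by a constant on each orbit $W\omega_i$. As the Cartan matrix is non-singular, we can thus arrange that all $\kappa_i=\kappa'_i=1$. For $v\in W$, let $t_v\in T$ be the element with $(v\omega_j)(t_v)=x_{v\omega_j}$ for all $j$. Since $\omega_i+s_i\omega_i+\sum_{j\neq i}a_{ji}\omega_j=0$, the equation $\kappa_i(v)=1$ says that $t_v=t_{vs_i}$. Hence $x_\mu=\mu(s)$ for a single $s\in T$, and likewise $y_\nu=\nu(s')$. So $g'$ and $sgs'$ have the same minors, and are equal.
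\end{proof}

The use of three disjoint curves in the next proof follows Bridgeman, Canary and Labourie~\cite{BCL}, who showed in this way that Hitchin representations are determined by traces of simple curves.

\begin{lemma}\label{kernel}
The automorphism $\Phi$ is geometric.
\end{lemma}
\begin{proof}
After composing with an automorphism of $G$, we may assume that every $\sigma_c$ is trivial. Choose disjoint oriented curves $c_1,c_2,c_3$ such that the surface $\Sigma'$ obtained by cutting along them is connected. Pick $q_i\in c_i$, with copies $q_i^\pm$ in $\Sigma'$. For $i\neq j$, an \emph{$(i,j)$-arc} is a simple arc in $\Sigma'$ from $q_i^+$ to $q_j^-$. Fix six such arcs $\alpha_{ij}$ with disjoint interiors, one for each ordered pair.

Let $\rho$ be very general, i.e., outside a suitable countable union of proper subvarieties. Trivialize the flat bundles of $\rho$ and $\rho'$ at the points $q_i$ so that $\rho(c_i)=\tau_i\in T$ and $\rho'(c_i)=z(c_i)\tau_i$. A path $\alpha$ between these points then has holonomies $g_\alpha,g'_\alpha\in G$.

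We may assume that distinct weights take distinct values on each $\tau_i$. We may also assume that $g_\alpha,g'_\alpha\in G^*$ for every $(i,j)$-arc $\alpha$. Indeed, $c_i$ and $\alpha c_j\alpha^{-1}$ map to part of a basis of a free quotient of $\pi$, so their holonomies can be prescribed freely. Thus each of these conditions holds on a dense open set. Put $r_\alpha(\mu,\nu)=\Delta_{\mu,\nu}(g'_\alpha)/\Delta_{\mu,\nu}(g_\alpha)$.

Let $\alpha$ be an $(i,j)$-arc and $\beta$ a $(j,i)$-arc disjoint from it. The loops $c_i^n\alpha c_j^{l}\beta$ are non-separating curves. By Lemma~\ref{consistent}, for the fundamental representation $V$ of highest weight $\omega$ and for all $n,l\in\Z$,
$$\tr_V(\tau_i^ng'_\alpha\tau_j^lg'_\beta)=\omega(z(\alpha\beta))\,\tr_V(\tau_i^ng_\alpha\tau_j^lg_\beta).$$
Comparing coefficients of $\mu(\tau_i)^n\nu(\tau_j)^l$, for $\mu,\nu\in W\omega$, gives
\begin{equation}\label{two}
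r_\alpha(\mu,\nu)\,r_\beta(\nu,\mu)=\omega(z(\alpha\beta)).
\end{equation}
In the same way, with $z_0=z(\alpha_{12}\alpha_{23}\alpha_{31})$ and $\mu,\nu,\eta\in W\omega$,
\begin{equation}\label{three}
r_{\alpha_{12}}(\mu,\nu)\,r_{\alpha_{23}}(\nu,\eta)\,r_{\alpha_{31}}(\eta,\mu)=\omega(z_0).
\end{equation}

Fixing one of the three weights in~\eqref{three} shows that Lemma~\ref{torus} applies to each of the three arcs. Changing the trivializations of $\rho'$ by elements of $T$, we can therefore arrange that $g'_{\alpha_{12}}=g_{\alpha_{12}}$ and $g'_{\alpha_{23}}=sg_{\alpha_{23}}$ with $s\in T$. Then~\eqref{three} reads $\nu(s)\,r_{\alpha_{31}}(\eta,\mu)=\omega(z_0)$. So $\nu(s)$ is constant on each orbit $W\omega$, which means that $s$ is central, and $g'_{\alpha_{31}}=z_0s^{-1}g_{\alpha_{31}}$.

Call a path $\alpha$ \emph{matched} if $g'_\alpha\in Z(G)g_\alpha$. Matched paths form a groupoid, which contains the $c_i$ and $\alpha_{12},\alpha_{23},\alpha_{31}$. By~\eqref{two}, it contains the other three $\alpha_{ij}$, and then every $(1,2)$-arc disjoint from $\alpha_{21}$.

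Cut $\Sigma'$ along $\alpha_{12}$ and $\alpha_{21}$, to get a connected surface $\Sigma''$. Its fundamental group, based at a copy of $q_1^+$, is generated by simple loops $\gamma$. For each of these, one of $\gamma^{\pm1}\alpha_{12}$ is homotopic to a $(1,2)$-arc disjoint from $\alpha_{21}$. So $\gamma$ is matched. All the copies of the $q_i$ in $\Sigma''$ are connected to one another by copies of the $c_i$ and the $\alpha_{ij}$. Hence every path in $\Sigma''$ between them is matched. By van Kampen's theorem, so is every loop in $\Sigma$ based at $q_1$.

Thus $\rho'=\chi\cdot\rho$ for some $\chi\co\pi\to Z(G)$. There are finitely many such $\chi$ and $X$ is irreducible, so one $\chi$ works for all $\rho$.
\end{proof}

\subsection{Conclusion}
Let $\Phi\in\mathcal G$ be liftable. By Lemmas~\ref{pants} and~\ref{intrinsic}, it permutes the rings $B_c$. The resulting permutation of curves, as well as its inverse, takes pants decompositions to pants decompositions, and so preserves disjointness. By Theorem~\ref{ivanov}, after composing with a mapping class, $\Phi$ preserves each $B_c$. By Lemma~\ref{kernel}, $\Phi$ is geometric.

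The group $\Mod(\Sigma)$ has finite index in the group of geometric automorphisms. By Lemma~\ref{lift}, it therefore has finite index in $\mathcal G$.

Now let $\Phi\in\mathcal G$ be arbitrary. Conjugation by $\Phi$ restricts to an isomorphism between two subgroups of finite index in $\Mod(\Sigma)$. By Theorem~\ref{ivanov}, after composing with a mapping class, $\Phi$ commutes with a subgroup of finite index. In particular, it commutes with a non-zero power of each Dehn twist $D_c$. By~\eqref{dehn}, it preserves each $B_c$, and by Lemma~\ref{kernel} it is geometric. This proves Theorem~\ref{main}.

For Corollary~\ref{closed}, it remains to see that a geometric automorphism determines its three ingredients. The mapping class is determined by the permutation of the rings $B_c$. The class of $\sigma$ in $\Out(G)$ and the character $\chi$ are then determined by the action on the rings $E_c$, for $c$ non-separating.\qed

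\begin{thebibliography}{99}

\bibitem{Ba} G. Baumslag, \emph{On generalised free products}, Math. Z. \textbf{78} (1962).

\bibitem{BHJL} I. Biswas, J. Hurtubise, L. C. Jeffrey and S. Lawton, \emph{Poisson maps between character varieties: gluing and capping}, arXiv:2104.05589.

\bibitem{BCL} M. Bridgeman, R. Canary and F. Labourie, \emph{Simple length rigidity for Hitchin representations}, Adv. Math. \textbf{360} (2020).

\bibitem{BT} F. Bruhat and J. Tits, \emph{Groupes r\'eductifs sur un corps local, I, II}, Publ. Math. IH\'ES \textbf{41} (1972) and \textbf{60} (1984).

\bibitem{CGP} V. Chernousov, P. Gille and A. Pianzola, \emph{Torsors over the punctured affine line}, Amer. J. Math. \textbf{134} (2012).

\bibitem{Fl} M. Florence, \emph{Points rationnels sur les espaces homog\`enes et leurs compactifications}, Transform. Groups \textbf{11} (2006).

\bibitem{FZ} S. Fomin and A. Zelevinsky, \emph{Double Bruhat cells and total positivity}, J. Amer. Math. Soc. \textbf{12} (1999).

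\bibitem{Ga} S. Gadgil, \emph{The Goldman bracket characterizes homeomorphisms}, C. R. Math. Acad. Sci. Paris \textbf{349} (2011).

\bibitem{Go} W. M. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. \textbf{85} (1986).

\bibitem{GM} W. M. Goldman and J. J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES \textbf{67} (1988).

\bibitem{GHJW} K. Guruprasad, J. Huebschmann, L. Jeffrey and A. Weinstein, \emph{Group systems, groupoids, and moduli spaces of parabolic bundles}, Duke Math. J. \textbf{89} (1997).

\bibitem{Iv} N. V. Ivanov, \emph{Automorphisms of complexes of curves and of Teichm\"uller spaces}, Internat. Math. Res. Notices (1997), no.~14.

\bibitem{Ki} S. Y. Kim, \emph{Algebraic mapping class group rigidity}, arXiv:2508.09421.

\bibitem{KR} J. Kuttler and Z. Reichstein, \emph{Is the Luna stratification intrinsic?}, Ann. Inst. Fourier \textbf{58} (2008).

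\bibitem{La} S. Lawton, \emph{Poisson geometry of $\SL(3,\C)$-character varieties relative to a surface with boundary}, Trans. Amer. Math. Soc. \textbf{361} (2009).

\bibitem{Li} J. Li, \emph{The space of surface group representations}, Manuscripta Math. \textbf{78} (1993).

\bibitem{Lu} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973).

\bibitem{MS} J. March\'e and C.-L. Simon, \emph{Automorphisms of character varieties}, Ann. H. Lebesgue \textbf{4} (2021), 591--603.

\bibitem{PX} D. Pickrell and E. Z. Xia, \emph{Ergodicity of mapping class group actions on representation varieties, II. Surfaces with boundary}, Transform. Groups \textbf{8} (2003).

\bibitem{Sc} G. W. Schwarz, \emph{Vector fields and Luna strata}, J. Pure Appl. Algebra \textbf{217} (2013); \emph{Quotients, automorphisms and differential operators}, J. Lond. Math. Soc. \textbf{89} (2014).

\bibitem{St} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES \textbf{25} (1965).

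\bibitem{Ti1} J. Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. \textbf{9} (1966).

\bibitem{Ti2} J. Tits, \emph{Strongly inner anisotropic forms of simple algebraic groups}, J. Algebra \textbf{131} (1990).

\bibitem{Vi} E. B. Vinberg, \emph{On invariants of a set of matrices}, J. Lie Theory \textbf{6} (1996).

\end{thebibliography}

\end{document}
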